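\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\SS{\mathbb S}
\def\eps{\varepsilon}
\def\W{\mathcal W}\def\E{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Spiral Minimal Products of Arbitrary Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every closed manifold $M$ of dimension $m\geq5$, we construct a minimal immersion of $M\times S^1$ into the round sphere $\SS^{m(m+3)-1}$. It is a spiral product whose generating curve has been replaced by $M$. The same construction immerses $M$ itself minimally into every sufficiently round member of a fixed family of ellipsoids. The method is to hold an arbitrary submanifold in place by chains of small twisted catenoids and to close all ends by spheres. A key ingredient is that, to first order, a Veronese sphere does not feel unequal speeds of rotation, whereas a great sphere does.
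\end{abstract}
\maketitle

\section{Introduction}

In this paper manifolds are smooth and connected, submanifolds are immersed, and $\SS^n$ is the unit sphere of $\R^{n+1}$. Closed minimal submanifolds of spheres are links of minimal cones, and a basic question is which manifolds occur among them. Every closed surface does: $\R P^2$ as the Veronese surface and all others by Lawson \cite{L}. In higher dimensions the known sources, such as group actions \cite{HsL,FT} and calibrations \cite{HL}, give special topological types.

Products are a natural way to enlarge the supply. Extending the Legendrian constructions of \cite{CLU,HK}, Li and Zhang \cite{LZ1,LZ2} spin two minimal submanifolds $M_1,M_2$ by a curve $\gamma\subset\SS^3$ and obtain spiral minimal products $S^1\times M_1\times M_2$. Zhang \cite{Z} allows $\gamma$ to have higher dimension, and finds such profiles among tori, doubled surfaces and certain self-shrinkers. Lai and Wei \cite{LW} realize $S^1\times M$ for isoparametric $M$. The topology of these examples comes from inputs that already solve a geometric equation. We show that no such input is needed.

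Throughout, $m\ge5$ and $N=m(m+3)/2$.

\begin{defn}
Let $\gamma=(\gamma_1,\dots,\gamma_N):M\to\SS^{N-1}$ be an immersion and $k_1,\dots,k_N$ positive integers. The spiral product generated by $\gamma$ is the immersion
\[
G_\gamma:M\times S^1\longrightarrow\SS^{2N-1}\subset\C^N,\qquad
(x,t)\longmapsto\big(\gamma_1(x)e^{ik_1t},\dots,\gamma_N(x)e^{ik_Nt}\big).
\]
\end{defn}

\begin{thm}\label{main}
Every closed manifold $M$ of dimension $m\geq5$ generates a spiral minimal product. In particular, $M\times S^1$ immerses minimally into $\SS^{m(m+3)-1}$. Moreover, for every $q\ge2$, $M\times S^q$ immerses minimally into some round sphere.
\end{thm}

There is no assumption on the orientability, fundamental group, characteristic classes or smooth structure of $M$, and for $M\times S^1$ the target depends only on $m$. The circle can be traded for an arbitrarily small eccentricity.

\begin{thm}\label{ell}
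For each $m\ge5$ there is a diagonal $N\times N$ matrix $B$ with the following property. Every closed $m$-manifold $M$ immerses minimally into the ellipsoid $(I-tB)^{1/2}\,\SS^{N-1}$ for all $t\in(0,t_M)$, where $t_M>0$.
\end{thm}

Since every finitely presented group is the fundamental group of a closed $5$-manifold, we get the following.

\begin{cor}
For every finitely presented group $\pi$, the sphere $\SS^{39}$ contains a closed minimal $6$-manifold with fundamental group $\pi\times\mathbb Z$.
\end{cor}

Here is the plan. When the ratios $k_j/k_1$ are close to $1$, we need $\gamma$ to be minimal for a nearly round metric. Place a tiny copy of $M$ near a point and cancel its mean curvature by the pull of many small necks. Each neck is the first in a sequence of necks joining affine planes, and each plane is finally closed up by a minimal sphere. The spheres form trees, so they do not change the topology. They are of two kinds. Veronese spheres move freely and pass a force from one neck to the next. Great spheres are held by the metric and absorb the force. We arrange the great spheres in chains that can hold a plane firmly at a dense set of positions.

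Several ingredients have known origins. The reduction to a weighted volume is that of Hsiang and Lawson \cite{HsL}, see also \cite{LZ2,Z}. Our necks are higher dimensional Hoffman--Osserman catenoids \cite{HO}, and planes were joined by related necks in \cite{AP}. Modelling many necks by Green's functions follows Kapouleas \cite{K}. The potential that they create is analogous to the one of Cioranescu and Murat \cite{CM}. The density argument for chains is modelled on the blenders of Bonatti and D\'iaz \cite{BD}.

The necks are studied in \S\ref{S2} and the chains in \S\ref{S3}. In \S\ref{S4} we attach them to $M$ in Euclidean space. In \S\ref{S5} we close up and prove Theorems \ref{main} and \ref{ell}. What remains open is stated in \S\ref{S6}, and two auxiliary lemmas are proved in \S\ref{S7}.

\section{Twisted Catenoids and Ropes}\label{S2}

By grouping coordinates, write
\[
\R^N=\R p\oplus\R^d,\qquad\R^d=U_1\oplus U_2\oplus W,
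\]
where $p$ is the first coordinate vector and $\dim U_1=\dim U_2=m$. Then $D:=\dim W\ge2m-1$. Put $\omega=|\SS^{m-1}|$ and $G_0=r^{2-m}/((m-2)\omega)$. A \emph{plane} is an affine $m$-plane in $\R^d$.

\subsection{Flux and energy}
A \emph{piece} is a complete minimal immersion $X$ of a finitely punctured closed $m$-manifold into $\R^d$ with planar ends. By this we mean that each end is a graph, over the exterior of a ball in a plane $P_a$, of a function whose $j$-th derivatives are $O(r^{2-m-j})$.

Since $2-m<-1<0$, the Jacobi operator $L$ is Fredholm of index zero between the weighted H\"older spaces of normal fields of size $O(r^{-1})$ and $O(r^{-3})$ \cite{LM}. On an end, a bounded Jacobi field equals $\xi+fG_0+O(r^{1-m})$ with constant vectors $\xi,f\perp P_a$. We call $X$ \emph{nondegenerate} if no nonzero Jacobi field tends to $0$ on all ends. In that case the implicit function theorem gives a unique nearby piece for all nearby positions of the planes.

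The \emph{flux} of a Killing field $Y$ through an end is $\mu_a(Y)=\oint\ip Y\nu$. Here the integral is over any cross-section, and the conormal $\nu$ points to the end. Its variation along a Jacobi field $J$ is
\[
\dot\mu_a(Y)=\oint\ip{\nabla_\nu J}{Y^\perp}-\ip J{\nabla_\nu Y^\perp}.
\]
Suppose $Y$ is tangent to $P_a$. Sending the cross-section to infinity shows that $\mu_a(Y)=0$, and that $\dot\mu_a(Y)=0$ if $J\to0$ on this end.

The \emph{energy} $\W$ of $X$ is defined by truncating each end over a ball of radius $R$ in its plane, subtracting the volumes of these balls from the volume, and letting $R\to\infty$. For nondegenerate $X$ it is a smooth function of the planes, invariant under rigid motions and homogeneous of degree $m$. By the first variation formula, its derivative when $P_a$ moves along $Y$ is $\mu_a(Y)$.

\subsection{Twisted catenoids}
Consider $(s,\vartheta)\mapsto(r(s)e^{i\varphi(s)}\vartheta,h(s))\in\C^m\times\R\subset\R^d$, where $\vartheta\in\SS^{m-1}\subset\R^m$. This is minimal exactly when the curve $(re^{i\varphi},h)$ is a geodesic for the length weighted by $r^{m-1}$. In arclength, with minimal radius $1$, the two conservation laws read
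\[
r^{m-1}h'=\cos\alpha,\qquad r^{m+1}\varphi'=\sin\alpha.
\]
We obtain a piece $C_\alpha$, the \emph{twisted catenoid}, whose lower and upper planes are $P_-=\R^m\times\{0\}$ and $P_+=e^{i\theta_\alpha}\R^m\times\{h_\alpha\}$. The piece $C_0$ is the catenoid. The numbers $\theta_\alpha,h_\alpha$ are continuous in $\alpha$, with $h_0>0$, $\theta_0=0$, and $\theta_\alpha>0$ for small $\alpha>0$. The lower end of $aC_\alpha$ is the graph of
\begin{equation}\label{end}
(\omega a^{m-1}\cos\alpha)\,G_0\,\partial_h+O(a^mr^{1-m}).
\end{equation}
By homogeneity, the energy of $aC_\alpha$ is $\omega a^mh_\alpha\cos\alpha/m$.

\begin{lem}\label{neck}
For all small $\alpha>0$:
\begin{itemize}
\item[(a)] $C_\alpha$ is nondegenerate.
\item[(b)] Let a Jacobi field $J$ tend to $0$ on the lower end, and let $J-Y^\perp$ tend to $0$ on the upper end for some Killing field $Y$. If $\dot\mu=0$, then $J=0$.
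\end{itemize}
\end{lem}
\begin{proof}
On $C_0\subset\R^{m+1}$, the components of a Jacobi field orthogonal to $\R^{m+1}$ are harmonic, so they vanish if they decay. Expand the remaining component in spherical harmonics. In degree $0$ the solutions come from the vertical translation and the dilation, and no combination decays at both ends. In degree $1$ the tilts grow, while the horizontal translations have the positive radial factor $r^{1-m}$. Comparison with this factor excludes decaying solutions of degree $\ge2$. So the decaying Jacobi fields of $C_0$ are the horizontal translations, and each of them pairs nontrivially with a tilt under $\dot\mu$.

Statement (b) holds for $C_0$. Indeed, $\dot\mu=0$ makes the coefficients of $r^{2-m}$ and $r^{1-m}$ on the lower end vanish, which kills the degrees $0$ and $1$. The higher degrees grow at most linearly, so they decay and hence vanish.

Now take counterexamples with $\alpha\to0$, normalized by the size of the motion of $P_+$ plus the $O(r^{-1})$ norm of the decaying part. As $r^{-1}$ is a barrier on the ends uniformly in $\alpha$, a subsequence converges to a nonzero Jacobi field of the same kind on $C_0$. This proves (b).

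For (a), note that when $0<\theta_\alpha<\pi$ the Killing fields tangent to $P_-$ or to $P_+$ span all translations in $\C^m$. They also span all rotations in the $2$-planes through $\partial_h$ and a vector of $\C^m$. So $\dot\mu$ vanishes on all tilts for every decaying Jacobi field. This passes to the limit and gives a contradiction.
\end{proof}

\subsection{Ropes}
Write $\W(P,P')$ for the energy of a piece close to a similar copy of $C_\alpha$. For $n\ge n_0$ choose $\alpha=\alpha_n\to0$ with $n\theta_\alpha=\pi/2$.

Let $T\perp U$ be $m$-dimensional subspaces, and let $P_0\parallel T$ and $P_n\parallel U$ be planes at distance $\ell>0$. An isometry $T\to U$ identifies $T\oplus U$ with $\C^m$. Using the common perpendicular as the $h$-axis, put $P_k=e^{ik\theta_\alpha}\R^m\times\{k\ell/n\}$ and join consecutive planes by twisted catenoids. We call this a \emph{rope}. The group $SO(U)$ acts freely on the ropes from $P_0$ to $P_n$.

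\begin{lem}\label{rope}
The $SO(U)$-orbit of a rope is a nondegenerate critical manifold of
\[
\mathcal R(P_1,\dots,P_{n-1})=\sum_{k=1}^n\W(P_{k-1},P_k).
\]
The critical value is $c_n\ell^m$, where $c_n=\omega\cos\alpha/(m(nh_\alpha)^{m-1})$. In particular $c_n\to0$ and $c_{n+1}/c_n\to1$.
\end{lem}
\begin{proof}
Being critical means that all $n$ necks have the same upward flux. The rope is invariant under $O(m)\times O(d-2m-1)$, so each flux is determined by its values on the invariant fields $\partial_h$ and $\partial_\varphi$. These fields are preserved by the screw motion carrying one neck to the next. Hence the rope is critical, and its energy is as stated.

An element of the kernel $\mathcal K$ of the Hessian gives Jacobi fields on the necks with a common $\dot\mu$. By Lemma \ref{neck}(b), applied to one neck after another, the element is determined by $\dot\mu$. Moreover, $\dot\mu$ vanishes on the Killing fields tangent to $P_0$ or $P_n$. Modulo these, only $\partial_h$ and the rotations $T\wedge U$ remain. So $\mathcal K$ injects equivariantly into
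\[
\R\oplus\R\oplus S^2_0\R^m\oplus\Lambda^2\R^m .
\]
The orbit accounts for $\Lambda^2\R^m$. If $\mathcal K$ were larger, it would contain a nonzero vector fixed by $O(d-2m-1)$ and by the diagonal matrices in $O(m)$.

Such a vector moves each $P_k$ by an element $v_k$ of the abelian Lie algebra $\R^{m+1}$ of vertical translations and diagonal phase rotations of $\C^m$, with $v_0=v_n=0$. On these vectors the Hessian is $\sum Q(v_k-v_{k-1})$ for a single quadratic form $Q$. A vector in the kernel of $Q$ gives a Jacobi field on one neck whose $\dot\mu$ vanishes on $\R^{m+1}$, and hence, by symmetry, identically. So $Q$ is nondegenerate by Lemma \ref{neck}(b). For an element of $\mathcal K$ the differences $v_k-v_{k-1}$ are therefore equal. Their sum is zero, so they all vanish.
\end{proof}

A \emph{slice} is a small disc through a rope, transverse to its orbit, in the space of $(P_1,\dots,P_{n-1})$. The next lemma says that a rope acts as a spring.

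\begin{lem}\label{spring}
Let the first neck of a rope be $aC_\alpha$. Translate $P_0$ infinitesimally by $\xi\perp T$. Either keep $P_1$ fixed, or keep $P_n$ fixed and let $(P_1,\dots,P_{n-1})$ solve the linearized critical point equation of $\mathcal R$ on a slice. In both cases $\xi$ determines the motion of the planes and the Jacobi field $J$ on the first neck. On the lower end,
\[
J=\xi-G_0K\xi+O(r^{1-m}),
\]
where $K$ is symmetric, vanishes on $U$, and is comparable to $a^{m-2}I$ on $(T\oplus U)^\perp$.
\end{lem}
\begin{proof}
Uniqueness follows from Lemmas \ref{neck} and \ref{rope}. Translating $P_0$ does not change any angle. So the energy in the first case, and the critical value on the slice in the second, is a positive multiple of $\dist(P_0+\xi,P)^m$, with $P=P_1$ or $P_n$. Its gradient in $\xi$ is the flux of translations through the lower end. Hence $K$ is its Hessian.
\end{proof}

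\section{Chains of Anchors}\label{S3}

The matrix $B$ will satisfy $Bp=0$. It will be positive on $W$, and equal to $\beta_1I$ on $U_1$ and $\beta_2I$ on $U_2$. Here $\beta_1\ne\beta_2$ are any positive numbers that are not eigenvalues of $B|_W$.

An \emph{anchor} is a plane $U_j+b$ with $b\perp U_j$, and we give it the energy $-\frac12\ip{Bb}b$. A \emph{chain} is a finite sequence of anchors, alternately parallel to $U_1$ and $U_2$, in which neighbours are joined by ropes. If $x_k$ is the $W$-component of $b_k$, the energy of a chain is
\[
\mathcal C=\sum c_{n_k}|x_{k+1}-x_k|^m-\tfrac12\sum\ip{Bb_k}{b_k}.
\]
The other components of the $b_k$ split off as a uniformly nondegenerate quadratic form, so we omit them here. Finite sequences always carry the supremum norm.

\begin{prop}\label{chain}
There are a positive diagonal matrix $B|_W$, an open ball $\mathbb B\subset W$ and a constant $C$ with the following property. For a dense set of $y\in\mathbb B$, some chain has a critical point of $\mathcal C$ with
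\[
x_1=y,\qquad\|(\operatorname{Hess}\mathcal C)^{-1}\|\le C,\qquad C^{-1}\le|x_{k+1}-x_k|\le C .
\]
\end{prop}
\begin{proof}
\emph{Step 1: one block.} For $\kappa\in\R_+^D$, let $\Lambda(\kappa)$ be the matrix of the quadratic form $\sum\kappa_k(\phi(k+1)-\phi(k))^2$ on $\R^{D+1}$. It is a Jacobi matrix. So its nonzero eigenvalues $\lambda_1<\dots<\lambda_D$ are simple, its unit eigenvectors satisfy $\phi_j(1)\ne0$, and $\phi_1(1)\phi_1(D+1)<0$. With $d_{jk}=\phi_j(k+1)-\phi_j(k)$ we have $\partial\lambda_j/\partial\kappa_k=d_{jk}^2$.

By the Cauchy--Binet formula, the $l$-th elementary symmetric function of the $\lambda_j$ is a polynomial in $\kappa$ with leading monomial $\kappa_1\cdots\kappa_l$. These polynomials are algebraically independent. So we can fix $\kappa$ with $(d_{jk}^2)$ invertible.

Put $B_0=\operatorname{diag}(\lambda_j)$ and
\[
F_t(x_1,\dots,x_{D+1})=\sum t_k|x_{k+1}-x_k|^m-\tfrac12\sum\ip{B_0x_k}{x_k}.
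\]
Let $x^j\in\R^{D+1}$ collect the $j$-th coordinates of the $x_k$. The gradient of $F_t$ in $x^j$ is $(\Lambda(\tilde\kappa)-\lambda_j)x^j$, where $\tilde\kappa_k=mt_k|x_{k+1}-x_k|^{m-2}$. So $x^j=\phi_j$ is a critical point $x^*$ for the value $t^*$ that makes $\tilde\kappa=\kappa$. Note that $y^*:=x_1^*\ne x^*_{D+1}$.

A solution $(\dot t,\dot x)$ of the linearized equation satisfies $(\Lambda(\kappa)-\lambda_j)\dot x^j+\Lambda(\dot\kappa)\phi_j=0$, where $\dot\kappa$ is the variation of $\tilde\kappa$. Pairing with $\phi_j$ gives $\sum_kd_{jk}^2\dot\kappa_k=0$. Hence $\dot\kappa=0$ and $\dot x^j=a_j\phi_j$. If $\dot t=0$, then $\dot\kappa=0$ says that $\sum_ja_jd_{jk}^2=0$, so $\dot x=0$. If $\dot x_1=0$, then all $a_j$ vanish, and so does $\dot t$. Therefore:
\begin{itemize}
\item[(i)] $x^*$ is a nondegenerate critical point of $F_{t^*}$;
\item[(ii)] $(t,x_2,\dots,x_{D+1})\mapsto\nabla F_t(x)$ is a local diffeomorphism at $(t^*,x^*)$.
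\end{itemize}

\emph{Step 2: infinitely many blocks.} We join the last point of each block to the first point $x_1'$ of the next by a weak term $\tau|x'_1-x_{D+1}|^m$. Fix a small ball $\mathbb B$ about $y^*$, a small $\tau>0$, and then a much smaller $\varpi>0$. Choose $\beta=c_n/\tau$ with $n$ so large that the numbers $c_{n'}/\beta$ are $\varpi$-dense near each $t_k^*$. Call $t$ \emph{admissible} if all its entries are such numbers, and set $B|_W=\beta B_0$. Then $\beta$ times the total function of finitely many admissible blocks is the energy of a chain.

Write $v^\sharp=m|v|^{m-2}v$. Given $x_1\in\mathbb B$ and $g=O(\tau)$, use (ii) to solve
\[
\nabla F_t(x)=\big(g,0,\dots,0,\tau(y^*-x_{D+1})^\sharp\big).
\]
Replace $t$ by a nearest admissible value, and solve the first $D$ equations again, successively for $x_2,\dots,x_{D+1}$. The last component of $\nabla F_t$ becomes $\tau(x_1'-x_{D+1})^\sharp$ for a point $x_1'=y^*+O(\varpi/\tau)\in\mathbb B$. Start the next block at $x_1'$ with $g=-\tau(x_1'-x_{D+1})^\sharp$. Beginning with any $y\in\mathbb B$ and $g=0$, we get an infinite critical sequence of admissible blocks, all close to $(t^*,x^*)$.

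\emph{Step 3: truncation.} Keep the first $l$ blocks. The equations then fail only in the last block, by $O(\tau)$. By (i), the Hessian is a uniformly invertible block diagonal matrix plus $O(\tau)$. So there is a true critical point within $O(\tau)$, and it satisfies the required bounds independently of $l$. Let $e_j$ be its distance from the infinite sequence in the $j$-th block, with $e_0=0$. For $j<l$ we have $e_j\le C\tau(e_{j-1}+e_{j+1})$. Thus $e_1\le C(2C\tau)^{l-1}\to0$ as $l\to\infty$.
\end{proof}

From now on $B$ is fixed. It depends only on $m$.

\section{Local Construction in Euclidean Space}\label{S4}

A \emph{configuration} consists of finitely many nondegenerate pieces and finitely many labelled planes. Each end is assigned to a plane to which it is asymptotic, each plane receives one or two ends, and the resulting incidence graph is a tree. Some planes are anchors, which may only be translated. The others are \emph{free}. The total energy
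\[
\E=\sum_{\text{pieces}}\W-\tfrac12\sum_{\text{anchors}}\ip{Bb}b
\]
is a smooth function of the positions of the planes.

\begin{defn}
A function is nondegenerate across a closed submanifold $\Gamma$ if, on each fibre of some tubular neighbourhood of $\Gamma$, it has a nondegenerate critical point at the centre.
\end{defn}

The function need not be constant on $\Gamma$. The aim of this section is the following.

\begin{thm}\label{local}
For every closed $m$-manifold $M$ there is a closed manifold $\Gamma$ of configurations across which $\E$ is nondegenerate. One piece is diffeomorphic to $M$ with finitely many punctures, and all others to $S^{m-1}\times\R$.
\end{thm}

\subsection{Approximate solution}
By \cite{W} there is an immersion $\iota:M\to\mathbb B\subset W$. Give $M$ the induced metric and let $H=\Delta\iota$. For small $\delta>0$ put $\rho=\delta^{1-1/m}$, so that
\[
\delta\ll\rho\ll\sqrt\delta,\qquad\rho^m=\delta^{m-1}.
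\]
The constants in $\lesssim$ and $\asymp$ do not depend on $\delta$.

Take the Voronoi cells of a maximal $\rho$-separated set. In each cell $Q$ choose two points $x_i,x_{i'}$, so that all chosen points are $\gtrsim\rho$ apart. Choose vectors $f_i,f_{i'}\in W$, normal to $M$ at these points, with
\begin{equation}\label{force}
|f_i|\asymp|f_{i'}|\asymp\rho^m,\qquad\Big|f_i+f_{i'}+\int_QH\Big|\lesssim\rho^{m+1}.
\end{equation}
For instance, take the normal projections of $-\frac12\int_QH\pm C\rho^m\nu$, with $\nu$ a unit normal at the centre and $C$ large. Set $U_{(i)}=U_1$ and $U_{(i')}=U_2$.

Fix $n=n_0$. At each $x_i$ place a rope from the tangent plane to an anchor $U_{(i)}+y_i$. Its axis passes through $\iota(x_i)$, and its direction and size are chosen so that the leading term of \eqref{end} is $f_iG_0$. Its necks have size $\asymp\delta$, and $y_i\in\mathbb B$. Each rope may be turned by an element of $SO(U_{(i)})$. Let $\sigma$ denote all these elements. Everything below is smooth and uniform in $\sigma$.

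Let $r$ be the distance to the nearest $x_i$, and put
\[
w_0=\delta,\qquad w_1=\sqrt\delta+(\delta/r)^{m-1},\qquad w=1+\delta^{-1}(\delta/r)^{m+1/4}.
\]
For $\delta\lesssim r\lesssim\rho$ one checks that
\begin{equation}\label{wts}
w\lesssim w_1/r,\qquad w_1^2/r\lesssim(\delta/r)^{1/4}w,\qquad\int_{Q\cap\{r\ge\delta\}}w\lesssim\rho^m.
\end{equation}
The Green's function $G$ of $\delta^{-1}-\Delta$ satisfies $|\nabla^jG|\lesssim s^{2-m-j}e^{-cs/\sqrt\delta}$ at distance $s$, for $j=0,1$. Also $G=G_0(1+O(s/\sqrt\delta))$ for $s\le\sqrt\delta$. It follows that
\begin{equation}\label{green}
\int_{r\ge\delta}|\nabla_xG(x,y)|\,w(y)\,dy\lesssim w_1(x)\qquad\text{for }r(x)\ge\delta.
\end{equation}
Indeed, the second term of $w$ near the closest $x_i$ contributes $(\delta/r)^{m-1}$, and by \eqref{wts} everything else contributes $\sqrt\delta$.

Define $v=\int G(\cdot,y)H(y)\,dy+\sum f_iG(\cdot,x_i)$. Then $\Delta(\iota+v)=v/\delta$ away from the poles. By \eqref{force}, a cell at distance $s\gg\rho$ contributes at most $C\rho^{m+1}s^{1-m}e^{-cs/\sqrt\delta}$ to $v$. The nearby cells contribute $O(\rho^2)$, apart from the nearest pole $x_i$. Summing, and then using the computation behind \eqref{green} and interior estimates, we get for $r\ge\delta$
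\begin{equation}\label{v}
|v-f_iG(\cdot,x_i)|\lesssim\rho\sqrt\delta\le\delta^{5/4},\qquad|\nabla^jv|\lesssim w_1r^{1-j}\quad(j\ge1).
\end{equation}

Let $r_1=\delta|\log\delta|$. Let $X_0$ be $\iota+v$ on $\{r\ge2r_1\}$, and continue it inside $r=r_1$ by the first neck of each rope. In between, interpolate by a cutoff in normal coordinates at $x_i$. Extend $r$ over the necks so that it is comparable to $\delta$ plus the distance from $\iota(x_i)$. On their upper halves, redefine
\[
(w_0,w_1,w)=(\delta^2/r,\ \delta^2/r^2,\ \delta^2/r^3).
\]
The first two inequalities of \eqref{wts} remain true.

Let $|\cdot|_k$ be the scale invariant $C^{k,1/2}$ norm on balls of radius $cr$. We regard normal fields as $\R^d$-valued functions, and set
\[
\|u\|=\sup\big(|u|/w_0+|\nabla u|_1/w_1\big),\qquad\|f\|'=\sup|f|_0/w.
\]

\begin{lem}\label{err}
The mean curvature of $X_0$ satisfies $|H_{X_0}|_k=o(1)\,w$ for each $k$, as $\delta\to0$.
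\end{lem}
\begin{proof}
On $\{r\ge2r_1\}$ it is $v^\perp/\delta+O(w_1^2/r)$. Here $|v|_k/\delta\lesssim\rho/\sqrt\delta+(\delta/r)^{m-2}$, and \eqref{wts} handles the other term. Where we interpolate, the two maps differ by $O(\delta^{5/4}+\delta^mr_1^{1-m})$ in $|\cdot|_{k+2}$, by \eqref{end}, \eqref{v} and interior estimates. This is $o(r_1^2w)$. Elsewhere $X_0$ is minimal.
\end{proof}

\subsection{Linear estimate}
All our ropes are similar to one model. Fix a slice for the model, with coordinate $z$, and rigid motions $g(z)$ that produce the corresponding motion of $P_1$, with $g(0)=\mathrm{id}$. Transport these to the $i$-th rope, and write its anchor as $U_{(i)}+y_i+\delta\zeta_i$.

For a normal field $u$, let $X_{u,z}$ be obtained from $X_0+u$ by applying $g(z_i)$ to the $i$-th end. The motion is cut off above the waist, in a region of size $\asymp\delta$. Define $\Psi=(\Psi_1,\Psi_2)$, a function of $(u,z,\zeta)$, as follows.
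\begin{itemize}
\item $\Psi_1$ is the mean curvature of $X_{u,z}$, projected to the normal bundle of $X_0$.
\item The $i$-th entry of $\Psi_2$ is $\delta^{-m}\partial_{z_i}\mathcal R$, except that the term of the first neck is replaced by the flux of $(\partial_{z_i}g)g^{-1}$ through the $i$-th waist of $X_{u,z}$.
\end{itemize}
We have $\Psi_2(0)=0$, and $\|\Psi_1(0)\|'\to0$ by Lemma \ref{err}.

The second derivatives of $\Psi$ are uniformly bounded on a fixed small ball. Indeed, the mean curvature is smooth in the first derivatives of a map and linear in its second derivatives, which here are $O(w_1/r)$. So its second variation along $u,u'$ is $O(w_1^2/r)\|u\|\|u'\|$, and \eqref{wts} applies. The terms involving $z$ and $\zeta$ live in regions of size $\delta$, where they are bounded by scaling.

\begin{lem}\label{lin}
For small $\delta$, both $D_{(u,z)}\Psi(0)$ and $L=D_u\Psi_1(0)$ have uniformly bounded inverses.
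\end{lem}
\begin{proof}
Both have index zero, so an a priori estimate suffices. We treat the first. For the second, put $z=0$ and use the other case of Lemma \ref{spring}.

\emph{Step 1: reduction to a supremum bound.} By the Codazzi equation,
\[
\Delta_{X_0}u-Lu=O\big(|A||\nabla u|+(|A|^2+|\nabla H_{X_0}|)|u|\big),
\]
where the second fundamental form $A$ is $O(w_1/r)$. Let $M_R=\{r\ge R\delta\}\subset M$, with $R$ large. There the metrics of $X_0$ and $M$ differ by $O(w_1)$. So \eqref{wts} and Lemma \ref{err} give
\begin{equation}\label{cmp}
|\Delta u-Lu|_0\lesssim R^{-1/4}w\,\|u\|\qquad\text{on }M_R.
\end{equation}
Cut $u$ off at $r\asymp R\delta$, apply $\delta^{-1}-\Delta$, and use \eqref{green} and Schauder estimates. On the remaining parts use Schauder estimates and, on the ends, the barrier $r^{-1}$. For large $R$ the term from \eqref{cmp} is absorbed, and we obtain
\begin{equation}\label{apr}
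\|u\|\lesssim\|Lu\|'+\delta^{-1}\sup|u|.
\end{equation}
Suppose now that $\delta\to0$, $\|u\|+|z|=1$ and $D\Psi(0)(u,z)\to0$. As $\|Lu\|'\lesssim|z|+o(1)$, we reach a contradiction once we show that $z\to0$ and $\delta^{-1}\sup|u|\to0$.

\emph{Step 2: the scale $\delta$.} Rescale any sequence of necks by $1/\delta$. A subsequence of $(u/\delta,z_i)$ converges to a solution of the linearized problem of Lemma \ref{spring}, for some $\xi$. Let $\bar u_i$ be the mean of $u$ over the sphere $r=R\delta$ about $x_i$, and let $K_i$ be the matrix of that lemma. Then, uniformly in $i$,
\begin{equation}\label{fl}
\oint_{r=R\delta}\partial_ru=K_i\bar u_i+\big(o(1)+O(R^{-1})\big)\delta^{m-1}.
\end{equation}

\emph{Step 3: the scale $\sqrt\delta$.} The bound $|\nabla u|\le w_1$ gives, for $x,x'\in M_R$,
\[
|u(x)-u(x')|/\delta\lesssim\dist(x,x')/\sqrt\delta+R^{2-m}+o(1).
\]
Rescale $M$ by $1/\sqrt\delta$ about any sequence of points. Along a subsequence, $u/\delta$ converges to a bounded Lipschitz map $\tilde u:\R^m\to T^\perp$, where $T\subset W$ is the limiting tangent space. The convergence is locally uniform on $M_R$, up to $O(R^{2-m})$.

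For a test function $\phi$ at this scale, Green's identity reads
\[
\int_{M_R}u\,\Delta\phi=\int_{M_R}\phi\,\Delta u+\sum_i\oint_{r=R\delta}(\phi\,\partial_ru-u\,\partial_r\phi).
\]
Divide by $\delta^{m/2}$ and use \eqref{wts}, \eqref{cmp} and \eqref{fl}. Letting $\delta\to0$ and then $R\to\infty$ gives $\Delta\tilde u=V\tilde u$. Here $V$ is a weak limit of the matrix valued measures with masses $\delta^{1-m/2}K_i$ at the rescaled points $x_i$.

Every rescaled cell has volume $\asymp\delta^{m/2-1}$ and carries one rope of each type. Since $U_1\perp U_2$, the sum $K_i+K_{i'}$ is comparable to $\delta^{m-2}I$ on the normal space. So $V$ is a bounded function, and $V\ge c>0$ on $T^\perp$. Thus $\Delta|\tilde u|^2\ge2c|\tilde u|^2$, and boundedness forces $\tilde u=0$.

As the base points were arbitrary, $\xi=0$ in Step 2. Hence every limit there vanishes. It follows that $z\to0$ and $\delta^{-1}\sup|u|\to0$.
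\end{proof}

\subsection{Proof of Theorem \ref{local}}
By the contraction principle, for $|\zeta|\le c$ the equation $\Psi=0$ has a unique small solution $(u,z)$. It is smooth in $(\zeta,\sigma)$, with uniformly bounded $\zeta$-derivative. Both operators of Lemma \ref{lin} remain invertible at this solution. Therefore $X_{u,z}$ is a nondegenerate piece. Moreover, $z$ is a nondegenerate critical point, on the product of the slices, of the energy of $X_{u,z}$ plus that of the other necks of the ropes.

Let $\mathcal M_\sigma$ be the critical value, as a function of the anchors $b_i=y_i+\delta\zeta_i$. Its derivative in $b_i$ is a flux of the last neck of the $i$-th rope, which is $\delta^{m-1}$ times a smooth function of $(z_i,\zeta_i)$. So in the supremum norm
\[
|\nabla\mathcal M_\sigma|\lesssim\delta^{m-1},\qquad\|\operatorname{Hess}\mathcal M_\sigma\|\lesssim\delta^{m-2}\qquad\text{for }|b_i-y_i|\le c\delta.
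\]

By Proposition \ref{chain}, we can make the $i$-th anchor the first one of a chain, with energy $\mathcal C_i$, whose critical point begins within $\delta^2$ of $y_i$. The bounds for these chains do not depend on $\delta$. Hence $\mathcal M_\sigma+\sum\mathcal C_i$ has a nondegenerate critical point within $O(\delta^{m-1})$ of that of $\sum\mathcal C_i$, and it depends smoothly on $\sigma$.

Finally, restore the free planes in the ropes of the chains, using Lemma \ref{rope}. The positions of all planes then fibre over a product of copies of $SO(m)$, one for each rope. We have found a smooth section that consists of nondegenerate critical points of $\E$ on the fibres. Its image is $\Gamma$.\qed

\section{Global Construction of Spiral Minimal Products}\label{S5}

Let $g$ be the round metric of $\SS^{N-1}$. For $\eps>0$ put $\eta=\eps^{m-2}$.

\begin{thm}\label{global}
Let $g_\eps=g+O(\eta)$ be antipodally invariant metrics on $\SS^{N-1}$. Suppose that on tangent $m$-planes their volume element is $1+\eta\psi_\eps+O(\eta^2)$ times the round one, where $\psi_\eps=O(1)$ and all bounds hold in $C^\infty$. Suppose also that
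\begin{equation}\label{psi}
\int_\Sigma\psi_\eps=-\frac{m+1}{2|\SS^m|}\int_\Sigma\ip{B_\eps x}x
\end{equation}
for every closed $g$-minimal $\Sigma^m$, where $B_\eps$ is diagonal, $B_\eps p=0$ and $B_\eps\to B$. Then every closed $m$-manifold $M$ immerses minimally into $(\SS^{N-1},g_\eps)$ for all small $\eps$.
\end{thm}

For the proof, fix the configurations of Theorem \ref{local}; only $\eps$ now tends to $0$. We work in $\R P^{N-1}$, with the chart $\R^d\ni x\mapsto[p+x]$.

\subsection{Closing the ends}
A \emph{cap} is a great $m$-sphere or a Veronese sphere (see \S\ref{S7}), regarded as an immersion $S^m\to\R P^{N-1}$. In both cases antipodal points have the same image, so a cap has two coincident sheets. All Jacobi fields of a cap come from Killing fields. This is classical for great spheres, and is Lemma \ref{ver} for Veronese spheres.

We assign a cap to every plane.
\begin{itemize}
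\item For a free plane $b+E$ with $b\perp E$, choose a Veronese sphere through $p$ with tangent space $E$. The choices form a closed manifold. Move it by the rotation in the plane of $p$ and $b$ that takes $[p]$ to $[p+\eps b]$. In the chart it is then tangent to $\eps b+E$.
\item For an anchor $b+U_j$, choose a linear map $S:U_j\to U_j^\perp\cap\R^d$. Take the great sphere spanned by $p+\eps b$ and the graph of $\eps S$.
\end{itemize}
Mark the two points of the cap over $[p+\eps b]$. The positions of the planes and these choices are our \emph{parameters}. For small $\eps$ they form local coordinates on the space of all positions of the caps. Put
\[
\hat\E=\E-\tfrac12\sum_{\text{anchors}}\tr\big(S^*(B-\beta_j)S\big).
\]
The new term is a nondegenerate quadratic form in $S$. So $\hat\E$ is nondegenerate across the closed manifold $\hat\Gamma$ of parameters that lie over $\Gamma$ and have $S=0$. We keep the parameters in a small compact neighbourhood of $\hat\Gamma$.

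Scale the pieces by $\eps$. Join each end to its own sheet of the corresponding cap, by interpolating between the two graphs at distance $r\asymp\eps^{3/4}$ from a marked point. Since the incidence graph is a tree, the result $\Sigma_0$ is a connected sum of $M$ with standard spheres. So it is diffeomorphic to $M$. It lifts to $\SS^{N-1}$, because the piece carrying $\pi_1(M)$ lies in the chart.

Extend $r$ so that $r\asymp\eps$ on the compact parts of the pieces and $r\asymp1$ on the caps away from the joins. Measure normal fields by $\sup r|u|_2/\eps^2$, and mean curvatures by $\sup r^3|f|_0/\eps^2$. The $g_\eps$-mean curvature of $\Sigma_0$ has the following norms:
\begin{itemize}
\item on the caps, $O(\eta/\eps^2)$;
\item on the pieces, where the metric is Euclidean up to $O(r^2+\eta)$, $O((r^4+\eta r^2)/\eps^2)$;
\item at the joins, $O\big((r^2+\eps r+\eps^{m-1}r^{2-m})\,r/\eps^2\big)$.
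\end{itemize}
All three tend to zero, because $m\geq5$.

\subsection{Reduction to finite dimensions}
On the $j$-th cap fix a nonzero cutoff $\chi_j\ge0$ that depends only on the distance to the marked points and vanishes near them. We seek a critical point $u$ of the $g_\eps$-volume of the normal graph over $\Sigma_0$, subject to
\begin{equation}\label{con}
\int\chi_j\ip uZ=0\qquad\text{for all $j$ and all Jacobi fields $Z$ of the $j$-th cap.}
\end{equation}
Equivalently, the gradient of the volume equals $\sum\chi_jZ_j$ for some Jacobi fields $Z_j$.

The linearization in $(u,Z_j)$ has index zero, and its inverse is uniformly bounded. To see this, take a normalized sequence violating the estimate. On a cap it converges to a solution of $LJ=\chi_jZ_j$ with $J=O(1/r)$. The singularities are removable, as $m-2>1$. Pairing with $Z_j$ gives $Z_j=0$, and then \eqref{con} gives $J=0$. Next rescale at points where $r|u|$ is almost maximal. The limit is either a nonzero decaying Jacobi field on a piece, or a nonzero harmonic function on $\R^m\setminus\{0\}$ bounded by $1/r$. Neither exists.

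The quadratic terms are uniformly bounded, because $|u|_2/r$ is at most $(\eps/r)^2$ times the norm of $u$. So the contraction principle gives a solution $\Sigma$, smooth in the parameters, with
\begin{equation}\label{small}
|u|_2=o(1)\,\eps^2/r.
\end{equation}
It is minimal outside the supports of the $\chi_j$. Let $\Phi_\eps$ be its $g_\eps$-volume.

\begin{lem}\label{red}
$\eps^{-m}d\Phi_\eps\to d\hat\E$ uniformly. At a critical point of $\Phi_\eps$, the submanifold $\Sigma$ is minimal.
\end{lem}
\begin{proof}
Vary the parameters of the $j$-th cap, and let $Y$ be a round Killing field that produces this motion of the cap and its marked points. The constraints \eqref{con} move along with $Y$. So $d\Phi_\eps$ is the first variation of $\Sigma$ along a field that equals $Y$ on the support of $\chi_j$ and vanishes on the other supports.

On the one hand, this first variation is $\int\chi_j\ip{Z_j}{Y^\perp+o(|Y|)}$. We can arrange that $Y^\perp=Z_j$ and $|Y|\lesssim|Z_j|$. Hence $Z_j=0$ at a critical point, which proves the second claim.

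On the other hand, cut the ends attached to this cap at $r=r_0\eps$, with $r_0$ large and fixed, and let $\Omega\subset\Sigma$ be the part containing the cap. Then
\[
d\Phi_\eps=\oint_{\partial\Omega}\ip Y\nu+\frac d{dt}\Big|_{t=0}\operatorname{Vol}_{g_\eps}(e^{tY}\Omega),
\]
with $\nu$ pointing into $\Omega$. After rescaling by $1/\eps$, the field $Y$ converges to a Euclidean Killing field that produces the motion of the plane. By \eqref{small}, the first term is therefore $\eps^m(d\sum\W+o(1))$.

The second term is $\eta\frac d{dt}\int_{e^{tY}\Omega}\psi_\eps+O(\eta^2)$, and $\eta^2=o(\eps^m)$ since $m\ge5$. Replacing $\Omega$ by the whole cap changes the derivative of the integral by $O(\eps^{3m/4})+o(\eps^2)=o(\eps^2)$, by \eqref{small}. As $\eta\eps^2=\eps^m$, it remains to differentiate $\eta\int_{\text{cap}}\psi_\eps$.

For a Veronese sphere this is constant, by \eqref{psi} and Lemma \ref{ver}. For a great sphere it is $-\frac\eta2\tr(B_\eps\Pi)$, where $\Pi$ is the projection to its span. Since $B_\eps$ is diagonal and $B_\eps p=0$, we have, in $C^1$,
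\[
\tr(B_\eps\Pi)=\text{const}+\eps^2\Big(\ip{Bb}b+\tr\big(S^*(B-\beta_j)S\big)+o(1)\Big).
\]
These are the remaining terms of $\hat\E$.
\end{proof}

By Lemma \ref{crit}, $\Phi_\eps$ has a critical point for all small $\eps$. This proves Theorem \ref{global}.

\subsection{Proofs of Theorems \ref{main} and \ref{ell}}
Let $q\ge1$, and let $Y_j$ be the standard map of $\SS^q$ into a unit sphere by harmonics of degree $k_j\geq1$. It has eigenvalue $\lambda_j=k_j(k_j+q-1)$ and induces $\lambda_j/q$ times the round metric \cite{T}. For $q=1$, it is $Y_j=e^{ik_jt}$.

The map $G=(\gamma_jY_j)_j$ induces the metric $\gamma^*g+\phi^2g_{\SS^q}$, where $\phi^2=\sum\lambda_j\gamma_j^2/q>0$. Its Laplacian has the components
\[
\Big(\phi^{-q}\operatorname{div}(\phi^q\nabla\gamma_j)-\lambda_j\gamma_j/\phi^2\Big)Y_j .
\]
So $\Delta G$ is parallel to $G$ exactly when $\gamma$ is critical for $\int_M\phi^q\,d\mathrm{vol}$. Up to a constant factor, this is the volume for the metric
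\[
g_\eps=(1+\ip{Ex}x)^{q/m}g,\qquad E=\operatorname{diag}(\lambda_j/\lambda_1-1).
\]
For each $\eps$, by taking $k_1$ large enough, we can choose the $k_j$ so that
\[
\frac q2E=-\frac{m+1}{2|\SS^m|}\,\eta B_\eps\qquad\text{with }|B_\eps-B|\le\eps.
\]
Theorem \ref{global} now gives Theorem \ref{main}.

The ellipsoid is isometric to $\SS^{N-1}$ with the metric $\ip{(I-tB)dx}{dx}$. Its volume element on a tangent plane $T$ is $1-\frac t2\tr_TB+O(t^2)$. On a closed minimal $\Sigma$ we have $\Delta\ip{Bx}x=2\tr_TB-2m\ip{Bx}x$, so that $\int\tr_TB=m\int\ip{Bx}x$. Hence \eqref{psi} holds with $B_\eps=B$ and $t=(m+1)\eta/(m|\SS^m|)$. This proves Theorem \ref{ell}.\qed

\section{Further Comments and Remarks}\label{S6}

Our examples are immersed, and we do not claim that they are embedded. The assumption $m\ge5$ is essential to the estimate $\eta^2=o(\eps^m)$, which makes Veronese spheres free. For $\dim M\le4$, Theorem \ref{main} applies to $M\times T^{5-\dim M}$.

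We have not removed the last circle. In a round sphere, the flux of every Killing field through a separating hypersurface of a closed minimal submanifold vanishes. So a tree of caps cannot exert a net force on $M$, and the method needs the unequal speeds $k_j$. Theorems \ref{main} and \ref{ell} nevertheless support the following.

\medskip\noindent{\bf Conjecture.} Every closed manifold immerses minimally into a round sphere.

\section{Appendix for the Global Construction}\label{S7}

The space $\mathcal H_2$ of quadratic spherical harmonics on $\SS^m$ has dimension $N$. A \emph{Veronese sphere} is a congruent copy of the standard minimal immersion $S^m\to\SS^{N-1}\subset\mathcal H_2$.

\begin{lem}\label{ver}
On a Veronese sphere, the mean of $\ip{Bx}x$ is $\tr B/N$ for every matrix $B$. Every Jacobi field on $S^m$ is the normal part of a Killing field.
\end{lem}
\begin{proof}
The first claim is Schur's lemma. The normal bundle is the homogeneous bundle over $SO(m+1)/SO(m)$ with the irreducible fibre $S^2_0\R^m$ and the canonical connection. So the Jacobi operator is a constant minus the Casimir operator.

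By Frobenius reciprocity and the branching rule \cite{GW}, the sections consist of the representations of highest weight $(l,j,0,\dots)$ with $l\ge2\ge j\ge0$, each occurring once. Their Casimir eigenvalues are $l(l+m-1)+j(j+m-3)$. The Killing fields form $\Lambda^2\mathcal H_2=(1,1)\oplus(3,1)$, and only the first summand is tangential. So the constant is the eigenvalue of $(3,1)$, namely $4m+4$.

For $j=0$ the eigenvalues begin with $2m+2,\,3m+6,\,4m+12$. For $j=1$ they begin with $3m,\,4m+4$, and for $j=2$ with $4m,\,5m+4$. They increase with $l$, so the kernel is exactly $(3,1)$.
\end{proof}

The last lemma is a standard consequence of the theory of functions that are quadratic at infinity, cf.\ \cite{CZ}.

\begin{lem}\label{crit}
Let $\E$ be nondegenerate across a closed manifold $\Gamma$. If $d\Phi_\eps\to d\E$ uniformly near $\Gamma$, then $\Phi_\eps$ has a critical point for all small $\eps$.
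\end{lem}
\begin{proof}
Use coordinates $(\sigma,z)$ on the normal bundle of $\Gamma$, and let $Q$ be the fibrewise quadratic part of $\E$. Let $\chi$ be a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. On the whole bundle, define
\[
\tilde\Phi=\Phi_\eps(\sigma,0)+Q+\chi(|z|/s)\big(\Phi_\eps-\Phi_\eps(\sigma,0)-Q\big).
\]
If $s$ and then $\eps$ are small, we have $|\partial_z\tilde\Phi|\ge c|z|$ for $|z|\ge s/2$. So $\tilde\Phi$ satisfies the Palais--Smale condition, and its critical points are critical for $\Phi_\eps$.

Since $\tilde\Phi-Q$ is bounded, for large $R$ the pair $(\{\tilde\Phi\le R\},\{\tilde\Phi\le-R\})$ lies between two such pairs for $Q$. The inclusion of these two is an isomorphism on mod $2$ homology. That homology is the reduced homology of the Thom space of the negative bundle of $Q$, which is nonzero. Hence $\tilde\Phi$ has a critical point.
\end{proof}

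\end{document}
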